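# Whitney's extension problems for Lipschitz spaces of higher order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the finiteness principle, and the existence of a bounded linear extension operator, for the spaces $C^k\Lambda^m_\omega(\mathbb R^n)$ and their homogeneous versions. The result holds for all $k,m,n$, all majorants $\omega$ and all subsets of $\mathbb R^n$, with constants depending only on $k,m,n$. In particular it covers the Zygmund spaces of every order. The main new tool is a linear selection theorem on trees with varying norms.

## 1. Introduction

Fix integers $n,m\ge1$ and $k\ge0$. An *$m$-majorant* is a continuous nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(0+)=0$ and $\omega(r)/r^m$ is nonincreasing. We normalize $\omega(1)=1$. For $F\in C^k(\mathbb R^n)$ put
$$
|F|_\omega=\max_{|\alpha|=k}\ \sup_{x,\ h\ne0}\frac{|\Delta_h^m\partial^\alpha F(x)|}{\omega(|h|)},\qquad 
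\|F\|_\omega=|F|_\omega+\max_{|\alpha|\le k}\|\partial^\alpha F\|_\infty ,
$$
where $\Delta^m_h$ is the $m$-th difference. These quantities define the spaces $\dot C^k\Lambda^m_\omega$ and $C^k\Lambda^m_\omega$. For $m=1$ one obtains $C^{k,\omega}$. For $k=0$ and $\omega(r)=r^s$ with $0<s<m$, one obtains the Besov space $B^s_{\infty,\infty}$, which is a Zygmund space when $s$ is an integer.

Two questions about these spaces, rooted in Whitney's work [W], are central to the program of Yu. Brudnyi and Shvartsman (see [BS2, BS3, BB2]).

* **Finiteness.** Does a function on a set $E\subset\mathbb R^n$ extend to an element of the space whenever its restrictions to all subsets of at most $N$ points have uniformly bounded extensions? Here $N$ should not depend on $E$.
* **Linearity.** Is there a bounded linear extension operator from the trace space on $E$?

### Previous results

* For $n=1$, finiteness follows from work of Whitney, Jonsson, Shevchuk and Galan; see the account in [S2].
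* For $k=0$ and $m=2$, finiteness is due to Shvartsman [S1], and linearity to Brudnyi and Shvartsman [BS1]. For $m=2$ they also treated the problem in which the whole $k$-jet is prescribed [BS3, BS4].
* For $m=1$, both questions were answered by Brudnyi and Shvartsman when $k=1$ [BS3, BS5], and by Fefferman for all $k$ [F1–F4]. This includes $B^s_{\infty,\infty}$ for non-integer $s$.
* For general $m$ there are results under geometric assumptions on $E$; see Jonsson and Wallin [JW]. In particular, A. and Yu. Brudnyi [BB1] used Remez inequalities to describe the trace space, and to construct a linear extension operator, when $k=0$, $\omega$ is quasipower and $E$ is Ahlfors regular of dimension greater than $n-1$.

For $m>2$, and for $m=2$ with $k>0$, finiteness is stated as an open problem in [S2, Problem 1.2]. To my knowledge, both questions have remained open even for $B^2_{\infty,\infty}(\mathbb R^2)$. We answer both affirmatively in all cases.

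### The result

We allow data more general than function values. For each $x\in E$ fix an ideal $I_x$ in the ring $\mathcal J_x$ of $k$-jets at $x$. A *datum* is a family $f=(f(x))_{x\in E}$ with $f(x)\in\mathcal J_x/I_x$. We write "$F=f$ on $S$" if the $k$-jet of $F$ at $x$ represents $f(x)$ for every $x\in S$. Maximal ideals give ordinary interpolation of functions, and zero ideals give interpolation of jets.

**Theorem 1.** *There are $N$ and $C$, depending only on $k,m,n$, with the following property. Let $\omega$ be an $m$-majorant, let $X$ be $C^k\Lambda^m_\omega$ or $\dot C^k\Lambda^m_\omega$, and let $E\subset\mathbb R^n$ and $(I_x)_{x\in E}$ be arbitrary. For a datum $f$ put*
$$
\|f\|_{(N)}=\sup_{S\subset E,\ \#S\le N}\ \inf\{\|F\|_X: F=f\text{ on }S\}.
$$
*Then there is a linear map $\mathcal E:\{f:\|f\|_{(N)}<\infty\}\to X$ such that*
$$
\mathcal Ef=f\ \text{ on }E,\qquad \|\mathcal Ef\|_X\le C\|f\|_{(N)} .
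$$

Thus $\|f\|_{(N)}$ is equivalent to the trace norm, and $\mathcal E$ is a bounded linear extension operator. Our value of $N$ is large, and we do not address its optimal value.

### The method

In $C^{k,\omega}$, a Taylor coefficient that the data determine at one scale stays determined at all larger scales. For Zygmund spaces this fails, because coefficients drift from scale to scale. A coefficient can alternate between being determined and being free arbitrarily often.

We cut the scales into ranges on each of which $r^k\omega(r)$ behaves like an integer power. Within one range we use Fefferman's theorem. The resulting local solutions do not match, and the main task is to correct them with a bound independent of the number of ranges. We do this on a tree whose nodes are chains of nested cubes (Theorem 4). Averaging over the chains then produces a function on $\mathbb R^n$.

Several ideas come from earlier work. The hierarchy of convex sets obtained from Helly's theorem is Fefferman's [F1]. Induction on free directions, and the use of trees, appear in the theory of Lipschitz selections [S1, FS]. The choice of scales is standard in interpolation theory [J], and the averaging is in the spirit of [LN].

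## 2. Tools

A *body* is a compact, convex, origin-symmetric set with nonempty interior in a finite-dimensional space. We use Helly's theorem: finitely many convex sets in $\mathbb R^d$ have a common point if every $d+1$ of them do.

**Lemma 2.** *Let $\sigma$ be a body in a space $M$ of dimension $D$. Let $a:Y\to M$ be linear, and let $R\subset Y$ be convex and symmetric with $\sigma\subset aR$. Then $a$ has a linear right inverse mapping $\sigma$ into $DR$. Also, if a seminorm is a norm on a $D$-dimensional subspace, there is a projection onto that subspace of norm at most $D$.*

*Proof.* Take an Auerbach basis. For the first assertion, lift its vectors to $R$. For the second, extend its coordinate functionals by Hahn–Banach. ∎

In particular, elements of a sum of a body and a compact symmetric convex set can be split into their two summands linearly, at the cost of a factor $D$.

Let $\mathcal P^{<q}$ denote the polynomials on $\mathbb R^n$ of degree less than $q$, and let $J_x^{<q}g\in\mathcal P^{<q}$ be the Taylor polynomial of $g$ at $x$.

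**Theorem 3 (Fefferman).** *For $q\ge1$ there is $k^\#=k^\#(q,n)$ with the following property. Let $Y\subset\mathbb R^n$ be finite, and let $\hat\sigma(x)\subset\mathcal P^{<q}$, $x\in Y$, be bodies. Assume they are Whitney convex with constant $A$: if $0<r\le1$, $P\in\hat\sigma(x)$, $V\in\mathcal P^{<q}$ and*
$$|\partial^\alpha P(x)|\le r^{q-|\alpha|},\qquad |\partial^\alpha V(x)|\le r^{-|\alpha|}\qquad(|\alpha|<q),$$
*then $J^{<q}_x(PV)\in A\hat\sigma(x)$.*

*Then there is a linear map $(y_x)_{x\in Y}\mapsto g$ from $(\mathcal P^{<q})^Y$ to $W^{q,\infty}(\mathbb R^n)$ such that the following holds. Suppose that for every $Y'\subset Y$ with $\#Y'\le k^\#$ some $g'$ of norm at most $1$ satisfies $J_x^{<q}g'-y_x\in\hat\sigma(x)$ on $Y'$. Then $\|g\|_{W^{q,\infty}}\le C$ and $J^{<q}_xg-y_x\in C\hat\sigma(x)$ on $Y$, where $C=C(q,n,A)$.*

This combines the finiteness theorem of [F3] with the linear extension theorem for Whitney convex sets in [F4], for the space $C^{q-1,1}$. For $q=1$ the bodies are intervals, and the statement is contained in [F1, F2].

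## 3. A linear selection theorem on trees

### 3.1. Statement

Let $\mathcal T$ be a finite tree with root $o$. We write $s\le t$ if $s$ lies on the path from $o$ to $t$, and then $t-s$ denotes the number of edges between them. The parent of $u$ is $u^-$, and "$t\to u$" means $t=u^-$. A *path* always runs away from the root.

Let $M$ be a real vector space of finite dimension. A *$(K,\kappa)$-frame* consists of a Euclidean space with an orthogonal decomposition $H=H_0\oplus\dots\oplus H_J$, and isomorphisms $\Phi_t:M\to H$, such that on each edge $t\to u$
$$\Phi_u\Phi_t^{-1}=\Delta_uU_u .$$
Here $\Delta_u$ acts on $H_j$ as a scalar $\lambda_{u,j}>0$, with $\lambda_{u,j+1}\le\kappa\lambda_{u,j}$. The operator $U_u$ has norm at most $K$ and is *unipotent*, meaning $(U_u-I)H_j\subset\bigoplus_{i<j}H_i$. Put $|p|_t=\|\Phi_tp\|$, and let $B_t$ be the unit ball of this norm.

Given weights $w_t>0$, set
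$$
\rho(s,t)=\sum_{s\le i<t}w_i,\qquad \rho^+(s,t)=\rho(s,t)+w_t,\qquad W_{s,t}=\sum_{s\le i<t}w_iB_i .
$$
Empty sums are zero. A *system of height $L$ with constant $C_0\ge1$* consists of a frame, weights, and the following objects:

* bodies $\sigma_0(t)\supset\dots\supset\sigma_L(t)$ in $M$;
* vector spaces $Y_t$, with symmetric convex subsets $R_0(t)\supset\dots\supset R_L(t)$;
* linear maps $a_t:Y_t\to M$, and linear maps $b_u:Y_t\to M$ for $t\to u$.

They must satisfy, whenever the indices are in range:

**(S1)** $\sigma_{\ell+1}(s)\subset C_0(\sigma_\ell(t)+W_{s,t})$ for $s\le t$.

**(S2)** $\sigma_{\ell+1}(t)\subset C_0\,a_tR_\ell(t)$.

**(S3)** If $h\in R_\ell(t)$, then $a_th\in C_0\sigma_\ell(t)$. Moreover, $b_uh\in C_0\sigma_\ell(u)$ and $b_uh-a_th\in C_0w_tB_t$ for $t\to u$.

In the application, $\sigma_\ell(t)$ describes the ambiguity in a local polynomial approximation, and $R_\ell(t)$ consists of corrections acting over one range of scales.

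For $d=(d_t)\in M^{\mathcal T}$ write $d_{[s,t]}=\sum_{s\le i\le t}d_i$, and define the norm
$$
\|d\|_\ell=\min\{\lambda\ge0:\ d_{[s,t]}\in\lambda(\sigma_\ell(t)+W_{s,t})\text{ for all }s\le t\}.
$$
For $h=(h_t)\in\prod Y_t$ put
$$(\delta h)_u=a_uh_u-b_uh_{u^-},$$
omitting the second term at the root. We write $h\in CR_\ell$ if $h_t\in CR_\ell(t)$ for every $t$. If $h\in R_0$, telescoping and (S3) give
$$
(\delta h)_{[s,t]}\in a_th_t-b_sh_{s^-}+C_0W_{s,t}.\tag{1}
$$
By (S1) and (S3), it follows that
$$
h\in R_{\ell+1}\ \Longrightarrow\ \|\delta h\|_\ell\le C.\tag{2}
$$

**Theorem 4.** *Let $L_D=6(2^D-1)$. For $D\ge0$ and $K\ge1$ there is $\kappa=\kappa(D,K)\in(0,\frac14]$ with the following property. For every system of height $L_D$ with a $(K,\kappa)$-frame and $\dim M\le D$, there is a linear map $d\mapsto h$ such that $\|d\|_{L_D}\le1$ implies*
$$
h\in CR_0,\qquad |d_t-(\delta h)_t|_t\le Cw_t\quad(t\in\mathcal T).\tag{3}
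$$
*Here $C$ depends only on $D,K,C_0$.*

It will matter that $\kappa$ does not depend on $C_0$.

### 3.2. Perturbing a frame

**Lemma 5.** *Let $\Psi_t:M\to H$ be isomorphisms with $\Psi_u\Psi_{u^-}^{-1}=\Delta_u(U_u+S_u)$, where $\Delta_u,U_u$ are as in a $(K,\kappa)$-frame. Suppose that $\sum\|S_u\|\le\varepsilon$ along every path. If $\kappa$ and $\varepsilon$ are small enough in terms of $\dim M$ and $K$, there are operators $G_t$ with $\|G_t-I\|\le\frac12$ such that $(G_t^{-1}\Psi_t)$ is a $(K+1,\kappa)$-frame.*

*Proof.* The unipotent operators of norm at most $K$ form a compact set, and their leading block minors equal $1$. So on a fixed neighborhood of this set, block Gaussian elimination gives a unique factorization $O=\mathsf L(O)\mathsf U(O)$, with $\mathsf L$ block lower triangular and $\mathsf U$ unipotent. Both factors are Lipschitz functions of $O$.

Put $G_o=I$, and for $t\to u$ define
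$$O_u=(U_u+S_u)G_t,\qquad G_u=\Delta_u\mathsf L(O_u)\Delta_u^{-1}.$$
Then $G_u^{-1}\Psi_u\Psi_t^{-1}G_t=\Delta_u\mathsf U(O_u)$.

Write $G_t=A_t+Z_t$, with $A_t$ block diagonal and $Z_t$ strictly block lower triangular. We have $\mathsf L(U_uA_t)=A_t$. Conjugation by $\Delta_u$ multiplies each strictly lower block by a factor at most $\kappa$. Hence, as long as $G_t$ is close to $I$,
$$
\|A_u-A_t\|\le C(\|Z_t\|+\|S_u\|),\qquad \|Z_u\|\le C\kappa(\|Z_t\|+\|S_u\|).
$$
If $C\kappa\le\frac12$, summation gives $\sum_{i\le u}\|Z_i\|\le\varepsilon$, and then $\|G_u-I\|\le C\varepsilon$. By induction on depth, the construction is therefore defined on all of $\mathcal T$. Finally, $\|\mathsf U(O_u)-U_u\|\le C\varepsilon\le1$. ∎

### 3.3. The case of a free direction

We prove Theorem 4 by induction on $D$. If $M=0$, take $h=0$. Assume the theorem for $D-1$, and put $L=L_{D-1}$, so that $L_D=2L+6$. Choose
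$$\kappa\le\min\{1/(4K),\ \kappa(D-1,K+2)\}$$
small enough that Lemma 5 applies with $K+1$ in place of $K$.

Discarding zero blocks, assume $H_0\ne0$. Multiplying $\Phi_t$ and $w_t$ by the same positive number leaves $w_tB_t$ unchanged, so we may assume $\lambda_{u,0}=1$ for all $u$. Then $M_0=\Phi_t^{-1}H_0$ and $\Phi_t|_{M_0}$ do not depend on $t$.

Let $[p]_t$ be the distance from $p$ to $M_0$ in the norm $|\cdot|_t$. Across an edge $t\to u$ we have $[p]_u\le\frac14[p]_t$, while the $H_0$-component of $\Phi_t p$ changes by at most $K[p]_t$. Hence
$$
[p]_t\le4^{-(t-s)}[p]_s,\qquad |p|_t\le C|p|_s,\qquad W_{s,t}\subset C\rho(s,t)B_t\qquad(s\le t).\tag{4}
$$

**Proposition 6.** *There is $\varepsilon_0=\varepsilon_0(D,K,C_0)>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and suppose that $\rho^+(o,t)\le c$ for all $t$. Suppose that there are a unit vector $e\in M_0$ and vectors $e_t\in M$ such that, for all $t$,*
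$$
c\,e_t\in\varepsilon\sigma_{L+3}(t),\qquad |e_t-e|_{t^-}\le\varepsilon,\qquad \sum_{o<i\le t}[e_i]_{i^-}\le\varepsilon.\tag{5}
$$
*(At the root, read $|\cdot|_{o^-}$ as $|\cdot|_o$.) Then there is a linear map $d\mapsto h$ such that $\|d\|_{L+2}\le1$ implies (3).*

*Proof.* All constants in this proof are independent of $\varepsilon$ and $c$. We solve the problem modulo $e_t$ by induction. The remaining error will have small norm, so that we can iterate.

**Step 1: projections.** Put $\hat e=\Phi_te$ and $\phi_t(p)=\langle\Phi_tp,\hat e\rangle$. Dividing $e_t$ by $\phi_t(e_t)=1+O(\varepsilon)$, we may assume $\phi_t(e_t)=1$. This replaces $\varepsilon$ by $C\varepsilon$ in (5). Define
$$M_t'=\ker\phi_t,\qquad B_t'=B_t\cap M_t',\qquad \Pi_tp=p-\phi_t(p)e_t .$$
Let $\Pi_{s,t}=\Pi_t\cdots\Pi_s$ be the product along the path from $s$ to $t$. Let $Z_{s,t}$ be the convex hull of $\{\pm e_i:s\le i\le t\}$. By (4), (5) and (S1),
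$$
Z_{s,t}\subset CB_t,\qquad cZ_{s,t}\subset C\varepsilon\,(\sigma_{L+2}(t)+W_{s,t}).\tag{6}
$$

Let $t\to u$ and $p\in M_t'$. Since $U_u$ is the identity on $H_0$,
$$
|\phi_u(p)|\le K[p]_t,\qquad [\Pi_up]_u\le\tfrac14\big([p]_t+K[p]_t[e_u]_t\big)\le\tfrac12[p]_t.\tag{7}
$$
Write $\langle p\rangle_s=|\phi_s(p)|+[p]_s\le 2|p|_s$. Iterating (7) gives, for every $p\in M$,
$$
[\Pi_{s,t}p]_t\le C2^{-(t-s)}\langle p\rangle_s,\qquad p-\Pi_{s,t}p\in C\langle p\rangle_sZ_{s,t}.\tag{8}
$$

Put $W'_{s,t}=\sum_{s\le i<t}w_i\Pi_{i,t}B_i'$. By (4), (6) and (8), $W'_{s,t}\subset CcB_t'$ and
$$W_{s,t}\subset CW'_{s,t}+CcZ_{s,t}\subset CW'_{s,t}+C\varepsilon\sigma_{L+2}(t)+C\varepsilon W_{s,t}.$$
For small $\varepsilon$ the last term can be absorbed, by comparing support functions. Thus
$$
W_{s,t}\subset C(W'_{s,t}+\sigma_{L+2}(t)).\tag{9}
$$
Set $\sigma_\ell'(t)=\sigma_\ell(t)\cap cB_t'$. For $\ell\le L+2$ we obtain
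$$
cB_t'\cap\big(\sigma_\ell(t)+W_{s,t}+cZ_{s,t}\big)\subset C(\sigma'_\ell(t)+W'_{s,t}).\tag{10}
$$
Indeed, by (6) and (9), an element of the left side lies in $C(\sigma_\ell(t)+W'_{s,t})$. Both the element and its second summand lie in $CcB_t'$, so its first summand does too.

**Step 2: a system of smaller dimension.** For $t\to u$ we have $\phi_t(e_u)=1+O(\varepsilon)$, so $\Pi_u:M_t'\to M_u'$ is an isomorphism. Since $\mathcal T$ is a tree, these maps identify all the $M_t'$ with one space of dimension at most $D-1$.

Let $\Psi_t=\Phi_t|_{M_t'}$, with values in $\hat e^\perp$, and let $\pi$ be the orthogonal projection onto $\hat e^\perp$. Write $\Phi_te_u=\xi_0+\xi_1$ with $\xi_0\in H_0$ and $\xi_1\perp H_0$. Then $\Psi_u\Pi_u\Psi_t^{-1}=\Delta_u(U_u'+S_u)$, where
$$
U_u'y=\pi U_uy-\langle U_uy,\hat e\rangle\,\pi\xi_0,\qquad S_uy=-\langle U_uy,\hat e\rangle\,\pi U_u\xi_1 .
$$
The operator $U_u'$ is unipotent for the decomposition $(H_0\cap\hat e^\perp)\oplus H_1\oplus\cdots$. Its norm is at most $K+1$, because $\|\pi\xi_0\|\le C\varepsilon$. Also $\|S_u\|\le K^2[e_u]_t$. By (5) and Lemma 5, the identified space has a $(K+2,\kappa)$-frame whose norms are within a factor $2$ of $|\cdot|_t$ on $M'_t$.

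Keep the weights $w_t$. For $\ell\le L$ use the bodies $\sigma'_\ell(t)$, together with
$$
Y_t'=a_t^{-1}M_t',\qquad R_\ell'(t)=\{h\in R_\ell(t):a_th\in cB_t'\},\qquad a_t'=a_t,\qquad b_u'=\Pi_ub_u .
$$
We check the axioms.

For (S1), let $p\in\sigma'_{\ell+1}(s)$. By (8), $\Pi_{s,t}p$ lies in $CcB_t'\cap(p+CcZ_{s,t})$. Now apply the original (S1) and (10).

Axiom (S2) and the first condition of (S3) are immediate. If $h\in R'_\ell(t)$ and $t\to u$, then $|b_uh|_u\le Cc$, so $\Pi_ub_uh\in C\sigma'_\ell(u)$ by (5). Finally, put $p=b_uh-a_th\in C_0w_tB_t$. Then
$$\Pi_up=\Pi_u\Big(p-\frac{\phi_t(p)}{\phi_t(e_u)}e_u\Big)\in Cw_t\Pi_uB_t'.$$
Under our identification, this is the last condition of (S3).

So the induction hypothesis applies to this *primed system*, with constants independent of $\varepsilon$.

**Step 3: solving modulo $e_t$.** Let $\|d\|_{L+2}\le1$. By (9), (S2) and Lemma 2 we can write, linearly in $d$,
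$$d_{[o,t]}=a_th_t^0+y_t,\qquad h^0\in CR_{L+1},\qquad y_t\in CW'_{o,t}.$$
Put $d^1=d-\delta h^0$. Then $\|d^1\|_L\le C$ by (2). Moreover $d^1_o=y_o=0$, and
$$d^1_u\in y_u-y_t+Cw_tB_t\qquad(t\to u).$$
By (8), $[y_t]_t\le C\sum_{i<t}2^{-(t-i)}w_i$. Telescoping and (7) now give, respectively,
$$
|d^1_{[s,t]}|_t\le Cc,\qquad \sum_{i\le t}\langle d_i^1\rangle_i\le Cc.\tag{11}
$$

Consider the family $(\Pi_td^1_t)$ in the primed system. By (8) and (11), its sum over $[s,t]$ is
$$\sum_{s\le i\le t}\Pi_{i,t}d_i^1\in d^1_{[s,t]}+CcZ_{s,t}.$$
By (10), this family has primed norm at most $C$ at level $L$. The induction hypothesis gives $h'\in CR_0'$, linear in $d$, such that
$$
z_u:=\Pi_u(d_u^1+b_uh'_{u^-})-a_uh_u'\in Cw_uB_u'.\tag{12}
$$
Consequently
$$
d_u-\delta(h^0+h')_u=z_u+\eta_ue_u,\qquad \eta_u=\phi_u(d^1_u+b_uh'_{u^-}).\tag{13}
$$

**Step 4: the error is small.** Put $x_t=a_th_t'\in M_t'$. We have $[x_o]_o\le Cw_o$. For $t\to u$ we have $b_uh'_t\in x_t+Cw_tB_t$, so (7) and (12) give
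$$
[x_u]_u\le\tfrac12[x_t]_t+C(w_t+w_u+\langle d^1_u\rangle_u),\qquad |\eta_u|\le K[x_t]_t+Cw_t+\langle d^1_u\rangle_u .
$$
Summing along a path and using (11), we get first $\sum[x_t]_t\le Cc$, and then $\sum|\eta_u|\le Cc$.

By (6), the linear operator $\mathsf K:d\mapsto(\eta_ue_u)$ has norm at most $C\varepsilon$ with respect to $\|\cdot\|_{L+2}$. Choose $\varepsilon_0$ so that this is at most $\frac12$. Apply the construction to $\tilde d=(I-\mathsf K)^{-1}d$, which has norm at most $2$. Then (13) becomes $d-\delta(h^0+h')=z$, which proves (3). ∎

### 3.4. Completion of the induction

We correct $d$ three times: first modulo $M_0$, then to control its sums along paths, and finally on small subtrees by Proposition 6. All choices are linear in $d$.

**Step 0: a length scale.** Put $\ell^*=L+5$. For a small $\varepsilon\in(0,\frac12)$ define
$$
\gamma_0(t)=\max\{\varepsilon|p|_t:\ p\in\sigma_{\ell^*}(t),\ [p]_t\le\varepsilon|p|_t\}>0 .
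$$
By definition,
$$
|p|_t\le\varepsilon^{-1}\max\{\gamma_0(t),[p]_t\}\qquad(p\in\sigma_{\ell^*}(t)).\tag{14}
$$
Regularize $\gamma_0$ by setting
$$
\gamma(t)=\max_{s\le t}\big(\gamma_0(s)-\rho(s,t)\big),\qquad c(t)=\min_{s\le t}\big(\gamma(s)+\rho(s,t)\big).
$$
Then $\gamma_0\le\gamma$ and $0<c\le\gamma$. On an edge $t\to u$,
$$\gamma(u)\ge\gamma(t)-w_t,\qquad c(u)=\min\{\gamma(u),c(t)+w_t\}.$$
It follows that $|c(t)-c(s)|\le\rho(s,t)$ for $s\le t$.

Call $t$ *rigid* if $\gamma(t)\le c(t)+2w_t$. The root is rigid. The edge relations also show that
$$
c(u)=c(t)+w_t\quad\text{if }t\to u\text{ and at least one of }t,u\text{ is not rigid}.\tag{15}
$$

If $w_v\le c(v)/8$, let
$$\mathcal T_v=\{t\ge v:\rho^+(v,t)\le c(v)/4\}.$$
We claim that, for suitable $\varepsilon$, Proposition 6 applies to the system restricted to $\mathcal T_v$, with $c=c(v)$.

Since $c(v)\le\gamma(v)$, there is $s\le v$ with $c(v)+\rho(s,v)\le\gamma_0(s)$. In particular $\rho(s,t)\le\gamma_0(s)$ on $\mathcal T_v$. Take $p\in\sigma_{\ell^*}(s)$ with $|p|_s=\gamma_0(s)/\varepsilon$ and $[p]_s\le\gamma_0(s)$. Its nearest point $p_0\in M_0$ satisfies $|p_0|_s\ge\gamma_0(s)/(2\varepsilon)$. By (S1), choose
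$$p_t\in C_0\sigma_{\ell^*-1}(t)\cap(p+C_0W_{s,t})\qquad(t\in\mathcal T_v).$$
By (4), $|p_v-p_0|_v\le C\gamma_0(s)$. For $t\to u$ in $\mathcal T_v$, (4) also gives
$$|p_u-p_0|_t\le C\gamma_0(s),\qquad [p_u]_t\le4^{-(t-s)}\gamma_0(s)+C_0\sum_{s\le i\le t}4^{-(t-i)}w_i .$$
The last bound sums to at most $C\gamma_0(s)$ along any path. So $e=p_0/|p_0|_s$ and $e_t=p_t/|p_0|_s$ satisfy (5) with $C\varepsilon$ in place of $\varepsilon$, where $C$ is independent of $\varepsilon$. Fix $\varepsilon=\varepsilon(D,K,C_0)$ with $C\varepsilon\le\varepsilon_0$. This proves the claim.

**Step 1: correction modulo $M_0$.** Let $\|d\|_{L_D}\le1$. The quotient $M/M_0$ inherits a $(K,\kappa)$-frame. Give it the larger weights $w_t+c(t)$. At level $\ell\le L$, use the images of $\sigma_{\ell+\ell^*+1}(t)$ and the sets $R_{\ell+\ell^*+1}(t)$, and compose $a_t,b_u$ with the quotient map. This is a system of height $L$, since $L+\ell^*+1=L_D$.

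By induction and (2), there is $h^1\in CR_{\ell^*+1}$ such that $d^1=d-\delta h^1$ satisfies
$$\|d^1\|_{\ell^*}\le C,\qquad [d_t^1]_t\le C(w_t+c(t)).$$

Put $\mu(s,t)=c(s)+\rho^+(s,t)$. Note that $\mu(s',t')\le\mu(s,t)$ whenever $s\le s'\le t'\le t$. By (4), $[d^1_{[s,t]}]_t\le C\mu(s,t)$. Write $d^1_{[s,t]}\in p+CW_{s,t}$ with $p\in C\sigma_{\ell^*}(t)$. Then $[p]_t\le C\mu(s,t)$ as well, and (14) gives
$$
|d^1_{[s,t]}|_t\le C\mu(s,t)\qquad\text{if }t\text{ is rigid}.\tag{16}
$$

**Step 2: control at all nodes.** Let $t^*$ be the last rigid node on the path from $o$ to $t$. By (S2) and Lemma 2, write
$$\sum_{t^*<i\le t}d_i^1=a_th_t^2+y_t,\qquad h^2\in CR_{\ell^*-1},\qquad y_t\in CW_{t^*,t},$$
with $h_t^2=0$ at rigid nodes. By (15), $\rho(t^*,t)\le c(t)$, so $|y_t|_t\le Cc(t)$. We claim that $d^2=d^1-\delta h^2$ satisfies
$$
\|d^2\|_{L+3}\le C,\qquad |d^2_{[s,t]}|_t\le C\mu(s,t)\quad\text{for all }s\le t.\tag{17}
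$$
The first bound follows from (2).

For the second, suppose first that $s=o$ or that $s^-$ is rigid. By (1),
$$d^2_{[s,t]}\in d^1_{[s,t^*]}+y_t+CW_{s,t},$$
where the first term is zero if $t^*=s^-$. The bound follows from (16) and (4).

Otherwise, let $s'<s$ be the child of $(s^-)^*$ on the path to $s$. The case just treated applies to both terms of $d^2_{[s,t]}=d^2_{[s',t]}-d^2_{[s',s^-]}$, and $\mu(s',t)=\mu(s,t)$ by (15). This proves (17).

**Step 3: localization.** Partition $\mathcal T$ into blocks by repeatedly taking a minimal unassigned node $v$.

* If $w_v>c(v)/8$, its block is $\{v\}$. Here $|d_v^2|_v\le Cw_v$ by (17), and no correction is needed.
* Otherwise, its block is $\mathcal S_v=\{t\ge v:\rho^+(v,t)\le c(v)/8\}$, and we call $v$ a *top*.

For a top $v$, let $\mathcal T_v^+$ consist of the nodes of $\mathcal T_v$ and their children. Each node $t$ belongs to at most eight of these sets. Indeed, let $v_1<v_2<\cdots$ be the corresponding tops. Then $\rho(v_j,t)\le c(v_j)/4$, so $\frac45c(t)\le c(v_j)\le\frac43c(t)$. Since $v_{j+1}\notin\mathcal S_{v_j}$,
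$$\rho(v_j,v_{j+2})\ge\rho^+(v_j,v_{j+1})>c(t)/10,$$
whereas $\rho(v_1,t)\le c(t)/3$.

Let $d^v$ equal $d^2$ on $\mathcal S_v$ and zero elsewhere. By (17) and (S1), $\|d^v\|_{L+2}\le C$ on $\mathcal T_v$. Proposition 6 gives $h^v\in CR_0$ on $\mathcal T_v$ with $|d^v_t-(\delta h^v)_t|_t\le Cw_t$ there. Summing from $v$ to $t$, and using (1) and (17), we get $|a_th_t^v|_t\le Cc(v)$. Hence
$$|b_uh_t^v|_u\le Cc(v)\qquad(t\in\mathcal T_v,\ t\to u).$$

For $t\ge v$ put
$$\chi_t^v=\min\big\{1,\ \big(2-8\rho^+(v,t)/c(v)\big)_+\big\}.$$
This equals $1$ on $\mathcal S_v$, vanishes off $\mathcal T_v$, and changes by at most $8w_u/c(v)$ across an edge $t\to u$. Extend $\chi^vh^v$ by zero outside $\mathcal T_v$. For $t\in\mathcal T_v$ and $t\to u$,
$$\delta(\chi^vh^v)_u=\chi_u^v(\delta h^v)_u+(\chi^v_u-\chi^v_t)\,b_uh_t^v ,$$
while $\delta(\chi^vh^v)_v=a_vh^v_v$. Since $\chi^vd^v=d^v$, the family $d^v-\delta(\chi^vh^v)$ is supported in $\mathcal T_v^+$ and has norm at most $Cw_u$ at each node $u$.

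By bounded overlap, $h=h^1+h^2+\sum_v\chi^vh^v$ satisfies (3). Theorem 4 is proved. ∎

## 4. Estimates in $C^k\Lambda^m_\omega$

From now on, constants depend only on $k,m,n$. Put
$$\nu=k+m,\qquad\mathcal P=\mathcal P^{<\nu},\qquad D=\dim\mathcal P,\qquad w(r)=r^k\omega(r),\qquad\tau(r)=\omega(r)/r^m .$$
The seminorm $|\cdot|_\omega$ vanishes on $\mathcal P$. Write $Q(x,r)=x+[-3r,3r]^n$. Taylor's formula and the equivalence of norms on $\mathcal P$ give, for $Q=Q(x,r)$,
$$
\sup_Q|G|\le\lambda,\ \ \|\nabla^\nu G\|_\infty\le\lambda r^{-\nu}\quad\Longrightarrow\quad\sup_{2Q}|\nabla^jG|\le C\lambda r^{-j}\quad(j\le\nu).\tag{18}
$$
Fix $\varphi\in C_c^\infty$ with $\varphi*P=P$ for all $P\in\mathcal P$, and put $F_r=F*r^{-n}\varphi(\cdot/r)$.

**Lemma 7.** *Let $|F|_\omega\le1$, $r>0$ and $Q=Q(x,r)$.*

*(a) We have $\|\nabla^j(F-F_r)\|_\infty\le Cw(r)r^{-j}$ for $j\le k$, and $\|\nabla^\nu F_r\|_\infty\le C\tau(r)$. In particular, $|F-J_x^{<\nu}F_r|\le Cw(r)$ on $Q$.*

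*(b) Suppose also that $|F|\le w(r)$ on $Q$. Then $|\nabla^jF|\le Cw(r)r^{-j}$ on $2Q$ for $j\le k$. If $\psi\in C_c^\infty(2Q)$ and $|\nabla^j\psi|\le r^{-j}$ for $j\le\nu$, then $|\psi F|_\omega\le C$.*

*(c) For each $\lambda$, the set $\{G:|G|_\omega\le\lambda,\ \sup_Q|G|\le\lambda\}$ is compact in $C^k_{\rm loc}(\mathbb R^n)$.*

*Proof.* (a) By the Whitney–Brudnyi inequality [B], on each cube of side comparable to $r$, every $k$-th derivative of $F$ is within $C\omega(r)$ of a polynomial of degree less than $m$. This gives the bounds for $\nabla^k(F-F_r)$ and $\nabla^\nu F_r$. For $j<k$, put $G=F-F_r$ and write
$$G=(G-G_r)+(F_r-(F_r)_r).$$
Apply Taylor's formula, with the bound on $\nabla^kG$ for the first term and the bound on $\nabla^\nu F_r$ for the second.

(b) Let $t\le r$. By (a) and (18), $|\nabla^jF_t|\le C\tau(t)r^{\nu-j}$ on $2Q$ for $j\le\nu$. Taking $t=r$ and using (a) gives the first assertion. Leibniz's rule gives
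$$\|\nabla^\nu(\psi F_t)\|_\infty\le C\tau(t),\qquad\|\nabla^k(\psi(F-F_t))\|_\infty\le C\omega(t).$$
With $t=|h|$, these bound $\Delta^m_h\nabla^k(\psi F)$ by $C\omega(|h|)$ for $|h|\le r$. For $|h|>r$, use $\|\nabla^k(\psi F)\|_\infty\le C\omega(r)$.

(c) The set is closed. For each fixed $t$, the functions $G_t$ are bounded in $C^\nu_{\rm loc}$. By (a), $G_t\to G$ in $C^k$ as $t\to0$, uniformly over the set. Apply the Arzelà–Ascoli theorem. ∎

Sections 5 and 6 prove the following local result.

**Proposition 8.** *There is $N=N(k,m,n)$ with the following property. Let $E\subset[-r_0/2,r_0/2]^n$ be finite, and let $\Lambda\ge w(r_0)$. Put*
$$\|F\|_*=\max\Big\{|F|_\omega,\ \Lambda^{-1}\sup_{Q(0,r_0)}|F|\Big\}.$$
*Then the conclusion of Theorem 1 holds with $\|\cdot\|_*$ in place of $\|\cdot\|_X$ throughout, and with $C=C(k,m,n)$.*

## 5. The system associated with $E$

### 5.1. Scales and the tree

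Give $\mathcal P$ the Euclidean structure in which the monomials are orthonormal, and grade it by degree. Let $K$ bound the norms of the translations $P\mapsto P(\cdot+z)$ for $|z|_\infty\le2$. Put $\kappa=\kappa(D,K)$ and $A=\kappa^{-m}$.

Fix $0<\eta<r_0$. We define $r_0>r_1>\dots>r_I$, stopping as soon as $r_I\le\eta$.

* If $\tau$ takes a value at least $A\tau(r_i)$, let $r_{i+1}$ be the largest $r$ with $\omega(r)\le\omega(r_i)/A$ and $\tau(r)\ge A\tau(r_i)$. By continuity, one of these is an equality.
* Otherwise, take any $r_{i+1}\le\min\{\eta,\kappa r_i\}$ with $\omega(r_{i+1})\le\omega(r_i)/A$. This is then the last step.

In both cases $r_{i+1}\le\kappa r_i$. Also,
$$
\sum_{i\ge j}\omega(r_i)\le C\omega(r_j),\qquad\sum_{i\le j}\tau(r_i)\le C\tau(r_j).\tag{19}
$$
Put $q_i=\nu$ if $\tau(r_{i+1})\le A\tau(r_i)$. Otherwise $\omega(r_{i+1})=\omega(r_i)/A$, and we put $q_i=k$. Either way,
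$$
A^{-1}\le\frac{w(r_{i+1})\,r_{i+1}^{-q_i}}{w(r_i)\,r_i^{-q_i}}\le A.\tag{20}
$$

The nodes of $\mathcal T$ at depth $i\le I$ are the sequences $v=(x_0,\dots,x_i)$ with
$$x_0=0,\qquad x_j\in r_j\mathbb Z^n,\qquad|x_j-x_{j-1}|_\infty\le r_{j-1}+r_j .$$
The parent is obtained by deleting the last entry. For such a node put
$$x_v=x_i,\qquad r_v=r_i,\qquad w_v=w(r_i),\qquad Q_v=Q(x_v,r_v).$$
If $v\to u$, then $Q_u\subset Q_v$. Different nodes may have the same cube, but different children of one node have different centers.

The maps $\Phi_vP=P(x_v+r_v\,\cdot)$ form a $(K,\kappa)$-frame on $M=\mathcal P$. The norm $|P|_v$ is comparable to $\sup_{Q_v}|P|$.

Let $v$ have depth $i<I$, and put $q=q_i$. For $g\in W^{q,\infty}(\mathbb R^n)$ and $v\to u$, define
$$\|g\|_v=w_v^{-1}\max_{j\le q}r_v^j\|\nabla^jg\|_\infty,\qquad J_ug=J^{<q}_{x_u}g,$$
with $J_ug=0$ if $q=0$. Then
$$
|J_ug|_v\le Cw_v\|g\|_v.\tag{21}
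$$

**Lemma 9.** *Suppose that $|F|_\omega\le1$, $P\in\mathcal P$, and $|F-P|\le w_v$ on $Q_v$.*

*(a) If $v$ is not a leaf, there is $g$ with $\|g\|_v\le C$ such that $|F-P-J_ug|\le Cw_u$ on $Q_u$ for every child $u$.*

*(b) For each $t\ge v$ there is $P'\in P+CW_{v,t}$ with $|F-P'|\le Cw_t$ on $Q_t$.*

*Proof.* (a) Let $G=F-P$, and let $\psi\in C_c^\infty(2Q_v)$ be a standard cutoff equal to $1$ near $Q_v$. If $q=k$, take $g=\psi G$. Then $\|g\|_v\le C$ by Lemma 7(b). If $q=\nu$, take $g=\psi G_{r_u}$. Then $\|g\|_v\le C$ by Lemma 7(a), (18) and (20). In both cases $|G-g|\le Cw_u$ on $Q_u$. Taylor's formula and (20) give $|g-J_ug|\le Cw_v(r_u/r_v)^q\le Cw_u$ there.

(b) Put $P_v=P$. For $v<i\le t$, use Lemma 7(a) to choose $P_i$ with $|F-P_i|\le Cw_i$ on $Q_i$. By (a) and (21), $P_u-P_i\in C(w_iB_i+w_uB_u)$ on each edge $i\to u$ of this path. Hence $P_t\in P+CW_{v,t}+Cw_tB_t$, which gives the claim. ∎

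### 5.2. The convex sets

Let $k^\#\ge1$ be admissible in Theorem 3 for all $1\le q\le\nu$, and put $N_\ell=(k^\#D+1)^\ell$. For $P\in\mathcal P$, a datum $f$ and $S\subset E$, define
$$
\|(P,f)\|_{v,S}=\inf_{F=f\text{ on }S\cap Q_v}\max\Big\{|F|_\omega,\ w_v^{-1}\sup_{Q_v}|F-P|,\ \Lambda^{-1}\sup_{Q_v}|F|\Big\}.
$$
This is a finite seminorm of the pair $(P,f)$. Put
$$
\|(P,f)\|_{v,\ell}=\max_{\#S\le N_\ell}\|(P,f)\|_{v,S},\qquad\sigma_\ell(v)=\{P:\|(P,0)\|_{v,\ell}\le1\}.
$$
The sets $\sigma_\ell(v)$ are bodies, decreasing in $\ell$. Taking $F=0$ shows that $w_vB_v\subset C\sigma_\ell(v)$.

**Lemma 10.** *(a) If $\|(P,f)\|_{v,\ell+1}\le1$ and $t\ge v$, there is $P'\in P+CW_{v,t}$ with $\|(P',f)\|_{t,\ell}\le C$.*

*(b) For each non-leaf $v$ and each $\ell$ there is a linear map $(y_u)_{v\to u}\mapsto g$, defined on families of elements of $\mathcal P$, with the following property. Suppose that $\|(P,f)\|_{v,\ell+1}\le1$, and that $\|(P_u,f)\|_{u,\ell}\le1$ and $y_u=P_u-P$ for all children $u$. Then*
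$$\|g\|_v\le C,\qquad P+J_ug-P_u\in C\sigma_\ell(u)\quad(v\to u).$$

*Proof.* (a) For $\#S\le N_\ell$ consider the convex set
$$\{P'\in P+CW_{v,t}:\|(P',f)\|_{t,S}\le C\}.$$
The union of any $D+1$ such sets $S$ has at most $N_{\ell+1}$ points. Apply Lemma 9(b) to a function $F$ that nearly attains the infimum for this union. It shows that the corresponding $D+1$ convex sets meet. Helly's theorem finishes the proof.

(b) Fix a set $\mathcal U$ of at most $k^\#$ children. For $\#S\le N_\ell$ consider the convex set
$$\big\{(J_ug')_{u\in\mathcal U}:\ \|g'\|_v\le C,\ \ \|(P+J_ug',f)\|_{u,S}\le C\text{ for all }u\in\mathcal U\big\}.$$
These sets lie in a space of dimension at most $k^\#D$. Any $k^\#D+1$ of them meet, by Lemma 9(a). Helly's theorem therefore gives $g'$ with
$$
\|g'\|_v\le C,\qquad J_ug'-y_u\in C\sigma_\ell(u)\quad(u\in\mathcal U).\tag{22}
$$
If $q=0$, this shows that $g=0$ works.

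Suppose $q\ge1$, and put $\hat\sigma_u=\sigma_\ell(u)\cap\mathcal P^{<q}$. By Lemma 2, choose projections $\pi_u:\mathcal P\to\mathcal P^{<q}$ with $\pi_u\sigma_\ell(u)\subset D\hat\sigma_u$. Then (22) gives
$$J_ug'-\pi_uy_u\in C\hat\sigma_u,\qquad y_u-\pi_uy_u\in C\sigma_\ell(u).$$
It is now enough to apply Theorem 3 to the polynomials $\pi_uy_u$ at the points $x_u$, after scaling lengths by $r_v$ and values by $w_v$. It remains to check Whitney convexity.

Let $0<r\le r_v$, $P\in\hat\sigma_u$ and $V\in\mathcal P^{<q}$. By (20), the scaled hypotheses on $P$ and $V$ imply
$$|\partial^\alpha P(x_u)|\le Cw_ur_u^{-q}r^{q-|\alpha|},\qquad|\partial^\alpha V(x_u)|\le r^{-|\alpha|}.$$
Hence $|\partial^\alpha(PV)(x_u)|\le Cw_ur_u^{-q}r^{q-|\alpha|}$ for all $\alpha$. We must show that $P'=J_u(PV)$ lies in $C\sigma_\ell(u)$.

If $r\le r_u$, then $P'\in Cw_uB_u$, which suffices.

If $r>r_u$, then on $2Q_u$
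$$|\nabla^jV|\le Cr_u^{-j},\qquad|\nabla^j(PV-P')|\le Cw_ur_u^{-j}\qquad(j\le\nu).$$
Given $S$ with $\#S\le N_\ell$, take $F$ nearly attaining $\|(P,0)\|_{u,S}$. With a standard cutoff $\psi\in C^\infty_c(2Q_u)$ equal to $1$ near $Q_u$, put
$$\tilde F=P'+\psi V(F-P)+\psi\,(PV-P').$$
Lemma 7(b), applied to $F-P$ and to the constant function $w_u$, gives $|\tilde F|_\omega\le C$. Near $Q_u$ we have $\tilde F=VF$. Since the $I_x$ are ideals, $\tilde F=0$ on $S\cap Q_u$. Also $|\tilde F|\le C\Lambda$ and $|\tilde F-P'|\le Cw_u$ on $Q_u$. Thus $P'\in C\sigma_\ell(u)$. ∎

For a non-leaf $v$, put $Y_v=\mathcal P\times W^{q,\infty}$ and
$$a_v(P,g)=P,\qquad b_u(P,g)=P+J_ug,$$
$$R_\ell(v)=\{(P,g):\ P\in\sigma_\ell(v),\ \|g\|_v\le1,\ P+J_ug\in\sigma_\ell(u)\text{ for all }v\to u\}.$$
For a leaf, put $Y_v=\mathcal P$, $a_v=\mathrm{id}$ and $R_\ell(v)=\sigma_\ell(v)$.

Lemma 10 with $f=0$ and $P_u=0$ gives (S1) and (S2), and (21) gives (S3). We have therefore constructed a system of any height, with $C_0=C_0(k,m,n)$.

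## 6. Proof of Proposition 8

Put $L=L_D$ and $N=N_{L+3}$. Let $\|f\|_{(N)}\le1$, computed using $\|\cdot\|_*$.

**Step 1: local solutions.** Fix a node $v$. By Lemma 7(a), any $D+1$ of the convex sets
$$\{P:\|(P,f)\|_{v,S}\le C\},\qquad\#S\le N_{L+2},$$
meet. By Helly's theorem, some $P$ satisfies $\|(P,f)\|_{v,L+2}\le C$.

To make this choice linear, let $\pi$ be a projection onto $\mathcal P\times\{0\}$ of norm at most $D$ for the seminorm $\|\cdot\|_{v,L+2}$. The pair $(P_v^0,f)=(\mathrm{id}-\pi)(P,f)$ does not depend on $P$. So $P^0_v$ is linear in $f$, and
$$\|(P_v^0,f)\|_{v,L+2}\le C.$$

Lemma 10(b) gives functions $g_v^0$, linear in $f$, with $\|g_v^0\|_v\le C$ and
$$d_u:=P_v^0+J_ug_v^0-P_u^0\in C\sigma_{L+1}(u)\qquad(v\to u).$$
Put $d_o=0$. For $s\le t$,
$$d_{[s,t]}=d_s+(P_s^0-P_t^0)+\sum_{s<u\le t}J_ug^0_{u^-}.$$
The three terms lie in $C(\sigma_L(t)+W_{s,t})$, by (S1), Lemma 10(a) and (21) respectively. Hence $\|d\|_L\le C$.

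**Step 2: matching.** Apply Theorem 4 to $d$, and put $(P_v,g_v)=(P_v^0,g_v^0)+h_v$, omitting $g_v$ at the leaves. These objects are linear in $f$, and they satisfy
$$
\|(P_v,f)\|_{v,0}\le C,\qquad\|g_v\|_v\le C,\qquad|P_v+J_ug_v-P_u|_u\le Cw_u\quad(v\to u).\tag{23}
$$

**Step 3: averaging.** Choose a smooth $\theta\ge0$, supported in $[-1,1]^n$, with $\sum_{z\in\mathbb Z^n}\theta(\cdot-z)=1$. Let $0\le\Theta_o\le1$ be a standard cutoff supported in $[-r_0,r_0]^n$ and equal to $1$ near $[-r_0/2,r_0/2]^n$. For $v\to u$ put
$$\Theta_u(x)=\Theta_v(x)\,\theta\big((x-x_u)/r_u\big).$$
Then $\sum_{u:\,v\to u}\Theta_u=\Theta_v$.

For $|\beta|\le\nu$ we have $\sum_{z}|\partial^\beta[\theta(x/r-z)]|\le(C/r)^{|\beta|}$, with equality when $\beta=0$. Leibniz's rule and the multinomial formula therefore give
$$
\sum_{\operatorname{depth}v=i}|\partial^\alpha\Theta_v|\le\Big(C\sum_{j\le i}r_j^{-1}\Big)^{|\alpha|}\le Cr_i^{-|\alpha|}\qquad(|\alpha|\le\nu).\tag{24}
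$$
Define the smooth function
$$
F^\eta=P_o+\sum_{i<I}G_i,\qquad G_i=\sum_{\operatorname{depth}u=i+1}\Theta_u\,(P_u-P_{u^-}).
$$

Fix a point $x$. For $v$ of depth $i$ put $T_v=J_x^{<q_i}g_v$, so that $|\nabla^jT_v(x)|\le Cw_vr_v^{-j}$ for all $j$. If $v\to u$ and $x\in\operatorname{supp}\Theta_u$, then Taylor's formula and (20) give $|T_v-J_ug_v|_u\le Cw_u$. By (23), $|P_u-P_v-T_v|_u\le Cw_u$. Now write
$$G_i=\sum_{\operatorname{depth}v=i}\Theta_vT_v+\sum_{\operatorname{depth}u=i+1}\Theta_u\,(P_u-P_{u^-}-T_{u^-}).$$
Differentiating at $x$, with the polynomials $T_v$ held fixed, and using (24), we obtain
$$|\nabla^jG_i(x)|\le C\big(w(r_i)r_i^{-j}+w(r_{i+1})r_{i+1}^{-j}\big)\qquad(j\le\nu).$$
In particular, $|G_i|\le Cw(r_i)$ and
$$
|\Delta_h^m\nabla^kG_i|\le C\min\{\omega(r_i),\ |h|^m\tau(r_{i+1})\}.\tag{25}
$$

We sum (25) over $i$.

* The indices with $r_i\le|h|$ contribute at most $C\omega(|h|)$, by (19).
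* Those with $r_{i+1}\ge|h|$ contribute at most $C|h|^m\tau(|h|)=C\omega(|h|)$, again by (19).
* At most one index has $r_{i+1}<|h|<r_i$. If $q_i=\nu$, then $\tau(r_{i+1})\le A\tau(|h|)$. If $q_i=k$, then $\omega(r_i)\le A\omega(|h|)$. So this term is also at most $C\omega(|h|)$.

Thus $|F^\eta|_\omega\le C$. By (23), $|P_o|\le C\Lambda$ on $Q_o$, and $\sum_i|G_i|\le Cw(r_0)\le C\Lambda$. Therefore
$$\|F^\eta\|_*\le C.$$

**Step 4: interpolation.** Let $x\in E$. Near $x$ the definition of $F^\eta$ telescopes to $\sum_v\Theta_vP_v$, where $v$ runs over the leaves with $x\in\operatorname{supp}\Theta_v$. Also $\sum_v\Theta_v=1$ near $x$.

For each such leaf, (23) provides $F^v$ with $F^v=f$ on $\{x\}$, $|F^v|_\omega\le C$, and $|F^v-P_v|\le Cw(r_I)$ on $Q_v$. Since $I_x$ is an ideal, $\sum_v\Theta_vF^v=f$ on $\{x\}$. By Lemma 7(b) and (24),
$$\Big|\nabla^j\Big(F^\eta-\sum_v\Theta_vF^v\Big)(x)\Big|\le C\omega(r_I)r_I^{k-j}\qquad(j\le k).$$
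The right side tends to $0$ with $\eta$.

Fix an ultrafilter along which $\eta\to0$. By Lemma 7(c), $F^\eta$ has a limit $\mathcal Ef$ in $C^k_{\rm loc}$ along it. The map $\mathcal E$ is linear, $\mathcal Ef=f$ on $E$, and $\|\mathcal Ef\|_*\le C\|f\|_{(N)}$. ∎

## 7. Proof of Theorem 1

**The space $C^k\Lambda^m_\omega$.** First let $E$ be finite. Take a standard smooth partition of unity $(\psi_z)_{z\in\frac12\mathbb Z^n}$, with $\psi_z$ supported in $z+[-\frac12,\frac12]^n$. Apply a translate of Proposition 8, with $r_0=\Lambda=1$, to the part of $E$ in this cube. Call the resulting operator $\mathcal E_z$, and put
$$\mathcal Ef=\sum_z\psi_z\,\mathcal E_zf .$$
Then $\mathcal Ef=f$ on $E$. An $m$-th difference involves $m+1$ points, and hence only boundedly many terms of this sum. Lemma 7(b) therefore gives $\|\mathcal Ef\|_\omega\le C\|f\|_{(N)}$.

For arbitrary $E$, fix an ultrafilter on the finite subsets $E'\subset E$ that contains $\{E':E'\supset S\}$ for every finite $S\subset E$. Take the limit of $\mathcal E_{E'}(f|_{E'})$ along it. The limit exists in $C^k_{\rm loc}$ by Lemma 7(c). It is linear in $f$, satisfies the same bound, and equals $f$ on $E$.

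**The space $\dot C^k\Lambda^m_\omega$.** Let $\mathcal Z=\{P\in\mathcal P:P=0\text{ on }E\}$. Since $\mathcal P$ has finite dimension, there is a finite $E_0\subset E$ with $\mathcal Z=\{P\in\mathcal P:P=0\text{ on }E_0\}$. Choose a projection $\pi:C(\mathbb R^n)\to\mathcal Z$ that depends on finitely many point values.

For fixed $f$ and $\lambda$, the set
$$
\{F:\ |F|_\omega\le\lambda,\ \ F=f\text{ on }E_0,\ \ \pi F=0\}\tag{26}
$$
is compact in $C^k_{\rm loc}$. Indeed, by Lemma 7(a) with $r=1$, each of its elements has the form $P+G$, where $P\in\mathcal P$ and $G$ lies in a fixed bounded subset of $C^k_{\rm loc}$. The map $P\mapsto(P|_{E_0},\pi P)$ is injective, so $P$ is bounded as well. The set is closed, and Lemma 7(c) applies.

Let $E'$ be finite with $E_0\subset E'\subset E$, and choose $r_0$ with $E'\subset[-r_0/2,r_0/2]^n$. Let $\mathcal E_{E',\Lambda}$ be the operator of Proposition 8 followed by $\mathrm{id}-\pi$. This last map changes neither the seminorm nor the data on $E$.

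As $\Lambda\to\infty$, the quantity $\|f|_{E'}\|_{(N)}$ computed with $\|\cdot\|_*$ decreases to the same quantity computed with $|\cdot|_\omega$. This is because only finitely many sets $S$ are involved. By the compactness of (26), we may take the limit of $\mathcal E_{E',\Lambda}f$ along a fixed ultrafilter with $\Lambda\to\infty$. We obtain a linear operator $\mathcal E_{E'}$ with
$$\mathcal E_{E'}f=f\text{ on }E',\qquad\pi\mathcal E_{E'}f=0,\qquad|\mathcal E_{E'}f|_\omega\le C\|f\|_{(N)} .$$
A final limit over $E'$, taken as before and again using the compactness of (26), gives the required operator $\mathcal E$. ∎
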